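# A character formula for reductive Lie algebras in all good characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group in characteristic $p$ satisfying the standard hypotheses. We classify the equivariantly simple $U_\chi(\mathfrak g)$-modules, for all nilpotent $\chi$ and all blocks, by dominant weights. We express their dimensions through stalks of parity sheaves on opposite affine Schubert varieties. For $\chi$ in standard Levi form we obtain the characters of all simple modules. This covers $\mathfrak{gl}_n$ for every $n$ and every $p$.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$. We assume only the *standard hypotheses*: the derived group is simply connected, $p$ is good, and $\mathfrak g$ has a nondegenerate invariant form.

Let $T$ be a maximal torus, with weights $X\supset X^+$, roots $\Phi\supset\Phi^+$ and Weyl group $W$. Put $N=|\Phi^+|$. Fix $\rho\in X$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple $\alpha$.

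The basic problem is to find the dimensions and characters of the simple $\mathfrak g$-modules. It reduces to the algebras $U_\chi=U_\chi(\mathfrak g)$ with $\chi\in\mathfrak g^*$ nilpotent [J1].

### 1.1. Previous results

Let $h$ be the Coxeter number.

* For $\chi=0$, Riche and Williamson gave a $p$-Kazhdan–Lusztig formula when $p\ge 2h-1$ [RW1], and Abe gave a description when $p>h$ [Ab]. For all $p$, an algorithm of Sobaje recovers the simple characters from the tilting characters of [RW2].
* For general $\chi$ and $p\gg0$, Bezrukavnikov and Mirković proved Lusztig's conjectures [BM]. Bezrukavnikov and Losev found Kazhdan–Lusztig formulas for equivariantly simple modules [BL]. The bound on $p$ is unspecified, and such formulas fail for some primes exponential in the rank [Wi].
* For $p>h$ and regular central character, Bezrukavnikov and Riche embedded the Hecke category into Harish-Chandra bimodules [BR]. Losev identified perverse Harish-Chandra bimodules with a Soergel-theoretic highest weight category [Lo]. Simple bimodules are studied in [GTW].

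Westaway [We] developed tilting theory for $\chi$ in standard Levi form, with the aim of extending the Riche–Williamson approach to such $\chi$. To my knowledge, outside special orbits and small ranks, no character formula for $\chi\neq0$ was known in an explicit range of primes. We prove one for all primes allowed by the standard hypotheses, including $p<h$.

### 1.2. The coefficients

Let $\check G$ be the complex dual group. The $\check G$-bundles on $\mathbb P^1$ are classified by their type $\mu\in X^+$. Fix a finite set $\Lambda\subset X^+$ that is closed downwards for the dominance order. Let $\mathcal M$ be the smooth variety of bundles of type in $\Lambda$, trivialized to order $n\gg0$ at $\infty$. It is stratified by type: $\mathcal M=\bigsqcup\mathcal M^\mu$.

The group $\mathbb G_m$ acts by rotating $\mathbb P^1$. Let $\varpi\subset\mathbb G_m$ be the group of $p$-th roots of unity, and put
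$$\mathcal X=\mathcal M^\varpi,\qquad \mathcal X^\mu=(\mathcal M^\mu)^\varpi .$$
The components of $\mathcal X$ are finite-dimensional models of Kashiwara's thick partial affine flag varieties. The closures of the strata are opposite Schubert varieties.

There is a unique indecomposable parity sheaf $\mathcal F^\lambda$ on $\overline{\mathcal X^\lambda}$ extending the constant sheaf $k$ on $\mathcal X^\lambda$ (Proposition 5.2). Define
$$d_{\lambda\mu}=\dim \mathrm H^\bullet(\mathcal F^\lambda_x)\quad(x\in\mathcal X^\mu),\qquad (c_{\lambda\mu})=(d_{\lambda\mu})^{-1}.$$
Both matrices are unitriangular. By Theorem 3 below, their entries do not depend on $\Lambda$ or $n$.

With rational coefficients, $d_{\lambda\mu}$ would be the value at $1$ of an inverse Kazhdan–Lusztig polynomial [KT]. So these numbers are to inverse Kazhdan–Lusztig polynomials what $p$-Kazhdan–Lusztig polynomials are to ordinary ones.

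### 1.3. Results

Let $K\subset G_\chi$ be a smooth subgroup. A *$(U_\chi,K)$-module* is a finite-dimensional $U_\chi$-module with a compatible rational $K$-action whose differential is the given action of $\operatorname{Lie}K$. A simple $(U_\chi,G_\chi)$-module restricts to a multiple of the sum of one $\pi_0(G_\chi)$-orbit of simple $U_\chi$-modules. For $\chi=0$ it is just a simple $G$-module.

For a nilpotent orbit $O$, let $\Phi_i$ be the set of roots of degree $i$ for its weighted Dynkin diagram. Let $W_0$ be the Weyl group of $\Phi_0$. Define elements of $\operatorname{Sym}(X_{\mathbb Q})$ by
$$J_O=\frac1{|W_0|}\sum_{w\in W}\ \prod_{\alpha\in\Phi_0\cup\Phi_1}w\alpha,\qquad f_{\lambda,j}=\frac1{j!}\sum_{\mu\le\lambda}c_{\mu\lambda}\sum_{w\in W}(w\mu)^j .$$

**Theorem 1.** *There is a bijection $\lambda\mapsto(\chi_\lambda,L_\lambda)$ from $X^+$ to the set of conjugacy classes of pairs consisting of a nilpotent $\chi$ and a simple $(U_\chi,G_\chi)$-module. It has the following properties.*

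*(a) Put $O=G\chi_\lambda$ and $a=N-\frac12\dim O$. Then $f_{\lambda,j}=0$ for $j<2a$, and*
$$f_{\lambda,2a}=(-1)^a\,p^{\,N-\dim O}\,\dim L_\lambda\cdot J_O .$$
*The $J_O$ are linearly independent, so this determines both $O$ and $\dim L_\lambda$.*

*(b) Every simple $U_\chi$-module occurs in some $L_\lambda$ with $\lambda\le\xi+p\sum_{\alpha>0}\alpha$ for a restricted weight $\xi$.*

Now let $\chi$ have standard Levi form for a set $I$ of simple roots. Let $\mathfrak l$ be the Levi subalgebra and $Z$ the centre of the Levi subgroup. The character group of $Z$ is $\Gamma=X/\mathbb ZI$, and the category $\mathscr C_\chi$ of [J1, We] is the category of $(U_\chi,Z)$-modules. It contains the baby Verma modules $Z_\chi(\xi)$ and their simple heads $L_\chi(\xi)$. We write $\operatorname{ch}$ for $\Gamma$-graded dimension and $e^{p\nu}$ for the grading shift.

Define the *height* on $\Gamma$ by pairing with $\sum_{\alpha\in\Phi^+\setminus\mathbb ZI}\alpha^\vee$. We complete $K(\mathscr C_\chi)$ by allowing infinite sums with heights tending to $-\infty$. Let $F\supset Z$ be the reductive part of $G_\chi$, and $\Phi_F^+\subset\Gamma$ its roots of positive height. For $\nu\in\Gamma$, "$\nu\to\infty$" means that $\langle\bar\nu,\alpha^\vee\rangle\to\infty$ for all simple $\alpha\notin I$, where $\bar\nu$ is the $W_I$-average of $\nu$.

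**Theorem 2.** *Let $\chi$ have standard Levi form.*

*(a) Suppose $\chi_\lambda=\chi$. With $\beta$ running over the weights of $Z$ on $\mathfrak g_\chi/\mathfrak l_\chi$,*
$$(-1)^a\prod_\beta(1-e^{p\beta})\cdot[L_\lambda]=\sum_{\mu\le\lambda}c_{\mu\lambda}\sum_{w\in W_I\backslash W}[Z_\chi(w\mu+(p-1)\rho)] .$$

*(b) Fix $\xi\in X$. For large $\nu$ there is a unique $\lambda(\nu)$, with $\chi_{\lambda(\nu)}=\chi$, such that $L_\chi(\xi+p\nu)$ is a constituent of maximal height of $L_{\lambda(\nu)}$. It can be read off from (a). Coefficientwise,*
$$\operatorname{ch}L_\chi(\xi)=\prod_{\beta\in\Phi_F^+}(1-e^{-p\beta})\cdot\limsup_{\nu\to\infty}\,e^{-p\nu}\operatorname{ch}L_{\lambda(\nu)} .$$
*The upper limit is a limit along suitable sequences. Along any such sequence the same identity holds for classes in the completed Grothendieck group. Hence the $d_{\lambda\mu}$ determine all multiplicities $[Z_\chi(\xi'):L_\chi(\xi)]$.*

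*(c) If $G=GL_n$, every simple $U_\chi$-module is itself isomorphic to some $L_\lambda$.*

Every nilpotent $\chi$ for $GL_n$ is conjugate to one in standard Levi form. For $\chi$ not of standard Levi form we compute, as in [BL], only the equivariantly simple modules.

Both theorems follow from a multiplicity formula, Theorem 3. Its proof quantizes Bezrukavnikov's construction of the Lusztig–Vogan bijection [Be] at the most singular central character, which exists for every $p$. The use of perverse bimodules follows [BM, Lo]. We then prove a modular form of the Bezrukavnikov–Finkelberg theorem. We combine it with Treumann's Smith theory, as in [LL, RW2], and with a Ringel duality between opposite stratifications in the spirit of [Y].

## 2. Equivariant modules at the Steinberg character

We use the standard consequences of our hypotheses [J1, J2, J3]:

* Centralizers in $G$ of elements of $\mathfrak g^*$ are smooth, and coroots are nonzero in $\mathfrak t$.
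* $p$ is not a torsion prime for $\check G$ or its Levi subgroups.
* $\operatorname{Sym}\mathfrak g$ has a good filtration.
* $U=U(\mathfrak g)$ is free over the polynomial ring $U^G$, and $\operatorname{gr}U^G=(\operatorname{Sym}\mathfrak g)^G$. These invariants cut out the reduced nilpotent cone $\mathcal N\subset\mathfrak g^*$.

Let $\pi:T^*\mathcal B\to\mathcal N$ be the Springer resolution. Put $\bar A_\nu=R\pi_*\mathcal O(\nu)$, where dominant weights give nef line bundles. Write $\nu^+$ for the dominant conjugate of $\nu$. For $\mu\in X^+$, the following hold in $D^b\operatorname{Coh}^G(\mathcal N)$ by [KLT] and [Ac, §§5–6].

* **(C1)** $\bar A_0=k[\mathcal N]$. The complex $\bar A_\mu$ lies in degree $0$. It has a good filtration, in which $H^0(\lambda)$ occurs $\dim H^0(\lambda)_\mu$ times.
* **(C2)** $\operatorname{Hom}^\bullet(\bar A_\nu,\bar A_\mu)=0$ unless $\mu\le\nu^+$, and $\operatorname{End}\bar A_\mu=k$.
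* **(C3)** Grothendieck duality exchanges $\bar A_\nu$ and $\bar A_{-\nu}$.

Let $\mathrm{St}$ be the simple $G$-module of highest weight $(p-1)\rho$. Let $\mathcal U$ be the reduction of $U$ at the character by which $U^G$ acts on $\mathrm{St}^*$. Put $\sigma=w_0\rho$, and let $\mathcal D$ be the sheaf of crystalline differential operators on $\mathcal O_{\mathcal B}(\sigma)$. It is an Azumaya algebra of rank $p^{2N}$ on $T^*\mathcal B^{(1)}$ [BMR]. By (C1), $R\Gamma(\mathcal D)=\mathcal U$ and $\operatorname{gr}\mathcal U=k[\mathcal N]$.

The algebra $\mathcal U$ is Azumaya over $\mathcal N^{(1)}$, as in [BMR, §5.2]. Indeed, its generic rank is $p^{2N}$, and its fibre at $0$ is the Steinberg block $\operatorname{End}(\mathrm{St}^*)$, of the same dimension. So it is locally free and Azumaya near $0$, and $0$ lies in every orbit closure. Comparing ranks gives $\mathcal D=\pi^{(1)*}\mathcal U$.

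Let $\chi$ be nilpotent, and let $P\supset G_\chi$ be its associated parabolic subgroup, so that $\chi(\mathfrak p)=0$. Put
$$\mathrm{St}_\chi=U_\chi\otimes_{U_0(\mathfrak p)}\mathrm{St}^{R_uP}.$$
This is a $(U_\chi,G_\chi)$-module of dimension $p^N$. The fibre $\mathcal U_{-\chi}$ is therefore $\operatorname{End}(\mathrm{St}_\chi^*)$.

**Lemma 2.1.** *For smooth $K\subset G_\chi$, the functor $L\mapsto \mathrm{St}_\chi^*\otimes L$ is an equivalence from $(U_\chi,K)$-modules to finite-dimensional $G_1K$-equivariant $\mathcal U_{-\chi}$-modules. It sends $\mathrm{St}_\chi\otimes V$ to $\mathcal U_{-\chi}\otimes V$.*

*Proof.* By Morita theory, a $K$-equivariant $\mathcal U_{-\chi}$-module is $\mathrm{St}_\chi^*\otimes L$ for a $K$-module $L$. An extension of the equivariance to $G_1K$ is a compatible restricted $\mathfrak g$-action extending that of $\operatorname{Lie}K$. Subtract the $\mathfrak g$-action on $\mathrm{St}_\chi^*$. The difference commutes with $\mathcal U_{-\chi}$, so it is a $\mathfrak g$-action on $L$, and it has $p$-character $\chi$. This construction is reversible. ∎

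Let $\mathcal C$ be the category of finitely generated weakly $G$-equivariant $\mathcal U$-modules, and put $D=D^b(\mathcal C)$. The category $\mathcal C$ is the weight one summand of the coherent sheaves on the $\mathbb G_m$-gerbe over $\mathcal N^{(1)}/G$ defined by $\mathcal U$. So [AB] gives $D$ a perverse t-structure, whose heart $\mathcal A$ has finite length. A complex is perverse if, for it and for its Grothendieck dual, $H^i$ is supported in codimension at least $2i$.

By [AB, §4] and Lemma 2.1, the simple objects of $\mathcal A$ correspond to conjugacy classes of pairs $(\chi,L)$ as in Theorem 1. The object $\mathrm{IC}(\chi,L)$ is supported on the closure of $O^{(1)}$, where $O=G\chi$. On $O^{(1)}$ it is the bundle with fibre $\mathrm{St}^*_\chi\otimes L$ at $-\chi$, placed in degree $a=\frac12\operatorname{codim}_{\mathcal N}O$.

## 3. Standard objects

For $\nu\in X$ and $\mu\in X^+$ put
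$$A_\nu=R\Gamma(\mathcal D\otimes_{\mathcal O}\mathcal O(\nu)),\qquad \nabla_\mu=A_\mu,\qquad\Delta_\mu=A_{w_0\mu}.$$
Refine the dominance order on $X^+$ to a total order $\preceq$ of type $\mathbb N$ having $\Lambda$ as an initial segment. Let $D_{\prec\mu}$ be the triangulated subcategory generated by the $A_\nu$ with $\nu^+\prec\mu$. Define $D_{\preceq\mu}$ similarly.

**Lemma 3.1.**

*(a) For a $G$-module $V$, the object $\mathcal U\otimes V$ is an iterated extension of the $A_\nu$, with $\nu$ running over the weights of $V$.*

*(b) Each $A_\nu$ is a nonzero object of $\mathcal A$.*

*(c) For $\mu\in X^+$ and $w\in W$ we have $[A_{w\mu}]=[A_\mu]$, and $A_{w\mu}\cong A_\mu$ modulo $D_{\prec\mu}$.*

*(d) Every object of $D$ is a summand of an object of the triangulated category $D'$ generated by the $A_\nu$.*

*Proof.* For (a), filter $\mathcal O_{\mathcal B}\otimes V$ by line bundles. For (b), $A_\nu$ and its dual are direct images of vector bundles under the semismall birational map $\pi^{(1)}$.

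(c) Let $\alpha$ be simple with $m=\langle\nu,\alpha^\vee\rangle>0$, and let $q:\mathcal B\to G/P_\alpha$ be the projection. Let $\mathcal V$ be the bundle on $G/P_\alpha$ attached to the Weyl module of the Levi subgroup with highest weight $\nu-\alpha-\sigma$. It has rank $m$. Twisting the relative Spencer resolution gives an exact sequence
$$0\to\mathcal D\otimes\mathcal O(\sigma+\alpha)\otimes q^*\mathcal V\to\mathcal D\otimes\mathcal O(\sigma)\otimes q^*\mathcal V\to\mathcal O(\sigma)\otimes q^*(\mathcal D_{G/P_\alpha}\otimes\mathcal V)\to0 .$$
The last term is killed by $Rq_*$, because $\langle\sigma,\alpha^\vee\rangle=-1$. So an iterated extension of the $A_{\nu-i\alpha}$ with $0\le i<m$ is isomorphic to one of the $A_{\nu-i\alpha}$ with $0<i\le m$. For $0<i<m$ we have $(\nu-i\alpha)^+<\nu^+$. This proves (c).

(d) A coherent equivariant $\mathcal D$-module has a finite resolution by modules $\mathcal D\otimes\mathcal V$ with $\mathcal V$ an equivariant bundle: take the Spencer resolution of a $G$-stable good filtration. So its derived global sections lie in $D'$. For $M\in D$ we have $M=R\Gamma(\mathcal D\otimes^L_{\mathcal U}M)$. For $r\gg0$ the map $R\Gamma(\tau_{<-r}(\mathcal D\otimes^L_{\mathcal U}M))\to M$ vanishes for degree reasons. Hence $M$ is a summand of $R\Gamma(\tau_{\ge-r}(\mathcal D\otimes^L_{\mathcal U}M))$. ∎

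**Lemma 3.2.** *Let $\mu\in X^+$ and let $\mathsf T$ be a tilting $G$-module.*

*(a) $\operatorname{Hom}^\bullet(D_{\prec\mu},\nabla_\mu)=0=\operatorname{Hom}^\bullet(\Delta_\mu,D_{\prec\mu})$, and $\operatorname{End}\nabla_\mu=k=\operatorname{End}\Delta_\mu$.*

*(b) $\operatorname{Hom}^\bullet(\mathcal U\otimes\mathsf T,\nabla_\mu)$ and $\operatorname{Hom}^\bullet(\Delta_\mu,\mathcal U\otimes\mathsf T)$ lie in degree $0$ and have dimension $\dim\mathsf T_\mu$.*

*Proof.* The analogous statements for the $\bar A_\nu$ follow from (C1)–(C3). Each object involved has a Rees version over the Rees algebra of $\mathcal U$. The equivariant $R\operatorname{Hom}$ between two such versions is a complex of graded $k[\hbar]$-modules, and each of its cohomology modules has grading bounded below. Its derived fibres at $\hbar=0$ and $\hbar=1$ are the commutative and the quantum $R\operatorname{Hom}$.

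By graded Nakayama, each quantum $\operatorname{Hom}^i$ is no larger than the commutative one. If the commutative groups are concentrated in one degree, the long exact sequence for $\hbar$ shows that the Rees cohomology is free, so the dimensions agree. ∎

**Proposition 3.3.** *The simple objects of $\mathcal A$ are the images $\mathrm{IC}_\lambda$ of the canonical maps $\Delta_\lambda\to\nabla_\lambda$, for $\lambda\in X^+$, and these are distinct. The other composition factors of $\Delta_\lambda$ have labels $\prec\lambda$.*

*Proof.* By Lemmas 3.1(b,c) and 3.2(a), the $\nabla_\mu$ form a quasi-exceptional set generating $D'$, with dual set $\{\Delta_\mu\}$. By [Be, Propositions 1 and 2], $D'$ has a bounded t-structure whose two halves are generated by the $\Delta_\mu[i]$ and the $\nabla_\mu[-i]$ with $i\ge0$. Its simple objects are as described.

By Lemma 3.1(b), the inclusion $D'\subset D$ is t-exact. By Lemma 3.1(d), every object of $\mathcal A$ is a summand of an object of the abelian category $\mathcal A\cap D'$, and hence belongs to it. ∎

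We define the bijection of Theorem 1 by $\mathrm{IC}_\lambda=\mathrm{IC}(\chi_\lambda,L_\lambda)$. The central result, proved in §6, is the following.

**Theorem 3.** *For all $\lambda,\mu\in X^+$ we have $[\Delta_\mu:\mathrm{IC}_\lambda]=d_{\lambda\mu}$.*

Put $\mathsf T_\Lambda=\bigoplus_{\mu\in\Lambda}\mathsf T(\mu)$ and $E=\operatorname{End}(\mathcal U\otimes\mathsf T_\Lambda)$. Let $e_\mu\in E$ be the projection onto $\mathcal U\otimes\mathsf T(\mu)$. Let $R=\operatorname{Hom}(-,\mathcal U\otimes\mathsf T_\Lambda)$, a contravariant functor to $E$-modules. Let $\mathcal A^\Delta\subset\mathcal A$ consist of the objects filtered by the $\Delta_\mu$ with $\mu\in\Lambda$.

**Proposition 3.4.** *The functor $R$ is exact on $\mathcal A^\Delta$. For $M,M'\in\mathcal A^\Delta$ it induces isomorphisms $\operatorname{Hom}^i(M,M')\cong\operatorname{Ext}^i_E(RM',RM)$. The module $R\Delta_\mu$ is a quotient of $Ee_\mu$.*

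*Proof.* Let $\langle\Delta_\nu\rangle$ be the triangulated category generated by $\Delta_\nu$. By [Be], it has a bounded t-structure whose heart $\mathcal H_\nu$ consists of the iterated extensions of its unique simple object $\Delta_\nu$. By Lemma 3.2(a), $\langle\Delta_\nu\rangle\cong D_{\preceq\nu}/D_{\prec\nu}$. Moreover every $M\in D$ is an iterated extension of objects $M_\nu\in\langle\Delta_\nu\rangle$, with larger $\nu$ coming first as subobjects, and
$$\operatorname{Hom}^\bullet(M,\nabla_\nu)=\operatorname{Hom}^\bullet(M_\nu,\Delta_\nu).$$

For $M=\mathcal U\otimes\mathsf T(\nu)$, Lemma 3.1(a,c) shows that $M_\nu$ is a nonzero object of $\mathcal H_\nu$. By Lemma 3.2(b) it has no higher morphisms to $\Delta_\nu$. Hence $\Delta_\nu$ has a projective cover $Q_\nu$ in $\mathcal H_\nu$, and $\operatorname{Hom}^{>0}(Q_\nu,\mathcal H_\nu)=0$.

Now take $M=\mathcal U\otimes\mathsf T(\mu)$ and any $\nu$. Since $\operatorname{Hom}^\bullet(M_\nu,\Delta_\nu)$ lies in degree $0$, the object $M_\nu$ lies in degrees $\le0$. A projective cover $Q_\nu^r\to H^0(M_\nu)$ lifts to $M_\nu$. The cone of the lift has no maps to shifts of $\Delta_\nu$, so it vanishes. Thus $M_\nu\in\mathcal H_\nu$.

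It follows that, for $\mu\in\Lambda$, the object $\Delta_\mu$ embeds in $\mathcal U\otimes\mathsf T(\mu)$ with cokernel in $\mathcal A^\Delta$. By Lemma 3.2(b), $R$ is exact on $\mathcal A^\Delta$, so $Ee_\mu$ surjects onto $R\Delta_\mu$.

By the horseshoe lemma, every $M'\in\mathcal A^\Delta$ embeds in a sum of copies of $\mathcal U\otimes\mathsf T_\Lambda$ with cokernel in $\mathcal A^\Delta$. Iterating gives a coresolution of $M'$. It computes $\operatorname{Hom}^i(M,M')$, and $R$ turns it into a projective resolution of $RM'$. This gives the isomorphisms. ∎

## 4. Modular Satake with loop rotation

Let $\mathrm{Gr}$ be the affine Grassmannian of $\check G$, with orbits $\mathrm{Gr}_\mu$. Let $\mathcal S$ be the geometric Satake equivalence [MV]. As $p$ is good, $\mathcal S$ takes tilting modules to parity complexes [MR].

Write $\mathrm H^\bullet_{\mathbb G_m}(\mathrm{pt})=k[\hbar]$. For $\mathbb G_m$-equivariant complexes put
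$$\overline{\operatorname{Hom}}=\operatorname{Hom}^\bullet_{\mathbb G_m}/(\hbar-1),\qquad\overline{\mathrm H}=\mathrm H^\bullet_{\mathbb G_m}/(\hbar-1).$$
Setting $\hbar=1$ is exact on graded modules, so these are $\mathbb Z/2$-graded cohomological functors.

**Proposition 4.1.** *There is an algebra isomorphism $E\cong\overline{\operatorname{End}}(\mathcal S\mathsf T_\Lambda)$ preserving the idempotents $e_\mu$.*

*Proof.* We work over $\mathbb Z_p$, where $G$, its tilting modules and $\mathcal S$ are all defined. Fix an embedding $\mathbb Z_p\subset\mathbb C$. Let $U_\hbar$ be the Rees algebra of $U$, and let $S=\operatorname{Sym}(\mathfrak t)[\hbar]=\mathrm H^\bullet_{\check T\times\mathbb G_m}(\mathrm{pt})$. For tilting modules $V,V'$ put
$$H^{\rm alg}=\operatorname{Hom}^G_{U_\hbar}(U_\hbar\otimes V,U_\hbar\otimes V'),\qquad H^{\rm geo}=\operatorname{Hom}^\bullet_{\check G\times\mathbb G_m}(\mathcal SV,\mathcal SV').$$
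Both are free of finite rank over $\mathbb Z_p$ in each degree, and both commute with base change to $k$ and to $\mathbb C$. For $H^{\rm alg}$ this follows from good filtrations. For $H^{\rm geo}$ it follows from parity [JMW], which also shows that $H^{\rm geo}$ is free over $\mathrm H^\bullet_{\check G\times\mathbb G_m}(\mathrm{pt})=S^W$.

There are maps $\gamma^{\rm alg}$ and $\gamma^{\rm geo}$, compatible with composition, from these two modules to
$$H^{\rm wt}=\bigoplus_{\nu\in X}S\otimes\operatorname{Hom}(V_\nu,V'_\nu).$$

* For $\gamma^{\rm alg}$, view $M=U_\hbar\otimes V$ as a Harish-Chandra bimodule and apply $M\mapsto M/(\mathfrak nM+M\mathfrak n')\cong S\otimes V$. Here $\mathfrak n,\mathfrak n'$ are opposite maximal nilpotent subalgebras. We identify $U_\hbar(\mathfrak t)$ with $S$ by the $\rho$-shift for which the origin, over $k$ and at $\hbar=1$, gives the central character of $\mathcal U$.
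* For $\gamma^{\rm geo}$, apply the $\check T\times\mathbb G_m$-equivariant weight functors of [MV]. They send $\mathcal SV$ to $S\otimes V_\nu$.

Over $\mathbb C$, [BF, Theorem 2] identifies $H^{\rm alg}$ with $H^{\rm geo}$. It does so by identifying the Kostant–Whittaker reduction of $U_\hbar\otimes V$ with the equivariant cohomology of $\mathcal SV$. After extending scalars to $S$, these two modules carry canonical filtrations. The associated graded functors are the two functors above, for matching choices of Borel subgroups. The isomorphism of [BF] is constructed to be the identity on $\bigoplus_\nu S\otimes V_\nu$; see also [GR]. Hence $\gamma^{\rm alg}$ and $\gamma^{\rm geo}$ have the same image over $\mathbb C$.

The group in [BF] is semisimple. Adding a central torus is immediate. Our $\rho$-shift differs from theirs by an automorphism $x\mapsto x+\hbar c(x)$ of $U_\hbar$, with $c$ a character of $\mathfrak g$, and this does not change the image.

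*Both maps are injective modulo $p$.* Modulo $(p,\hbar)$, the map $\gamma^{\rm alg}$ restricts equivariant maps $\mathfrak g^*\to\operatorname{Hom}(V,V')$ to $\mathfrak t^*$. This is injective because $G\mathfrak t^*$ is dense. By the grading, $\gamma^{\rm alg}$ is injective modulo $p$.

The weights of $\check T\times\mathbb G_m$ on the Iwahori orbits in $\mathrm{Gr}$ have the form $\alpha^\vee+m\hbar$, and they are nonzero modulo $p$. So the localization theorem applies over $k$. Over the fraction field of $S\otimes k$, morphisms are determined by their stalks at the fixed points, and these stalks are the weight functors. Since $H^{\rm geo}$ is free over $S^W$, the map $\gamma^{\rm geo}$ is injective modulo $p$.

The two images are therefore saturated $\mathbb Z_p$-submodules of $H^{\rm wt}$ with the same complex span. So they coincide. We obtain an $S^W$-linear isomorphism $H^{\rm alg}\cong H^{\rm geo}$ compatible with composition.

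Now tensor with $k$, set $\hbar=1$, and kill the augmentation ideal of $\mathrm H^\bullet_{\check G}(\mathrm{pt})$. By freeness, $H^{\rm geo}$ becomes $\overline{\operatorname{Hom}}(\mathcal SV,\mathcal SV')$. The Koszul resolution of $\mathcal U$ by copies of $U$ has terms with good filtrations, so $H^{\rm alg}$ becomes $\operatorname{Hom}_G(V,\mathcal U\otimes V')$. ∎

The localization argument also gives the following fact.

**(4.2)** For tilting $V$, the stalk and the costalk of $\mathcal SV$ at $t^\mu$ have total dimension $\dim V_\mu$.

## 5. Two transverse stratifications

A point of $\mathrm{Gr}$ is a bundle on $\mathbb P^1$ trivialized away from $0$. For $n\gg0$, the space $\mathcal M$ is a smooth variety [V, Lemma 3.1], and $\mathrm{Gr}_\Lambda=\bigcup_{\mu\in\Lambda}\mathrm{Gr}_\mu$ is a closed subvariety of it. We use the following standard facts; see [Z, §2.3].

* The strata $\mathcal M^\mu$ are the orbits of the group changing the trivialization.
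* $\mathrm{Gr}_\nu$ meets $\mathcal M^\mu$ only if $\mu\le\nu$. Moreover $\mathrm{Gr}_\mu\cap\mathcal M^\mu$ is the partial flag variety $\Pi_\mu=\check Gt^\mu$.
* $\mathrm{Gr}_\mu$ and $\mathcal M^\mu$ are affine space bundles over $\Pi_\mu$. The group $\mathbb G_m$ contracts them onto $\Pi_\mu$ in opposite directions.
* All intersections $\mathrm{Gr}_\nu\cap\mathcal M^\mu$ are transverse, because $\check{\mathfrak g}[t]+\check{\mathfrak g}[[t^{-1}]]=\check{\mathfrak g}((t^{-1}))$.

Taking $\varpi$-fixed points, the same facts hold for $\mathcal X=\bigsqcup\mathcal X^\mu$ and $Y=\bigsqcup Y_\mu$, where $Y_\mu=\mathrm{Gr}_\mu^\varpi$. The $Y_\mu$ are $\check G[[t^p]]$-orbits in partial affine flag varieties of $\check G((t^p))$ [RW2, §4].

In either setting, let $i_\mu$ be the inclusion of $\mathrm{Gr}_\mu$ or $Y_\mu$, and let $j_\mu$ be the inclusion of $\mathcal M^\mu$ or $\mathcal X^\mu$. A complex is *even* if its $*$- and $!$-restrictions to all strata are sums of even shifts of constant sheaves.

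**Lemma 5.1.** *Let $\mathcal E$ be an equivariant complex on $\mathrm{Gr}_\Lambda$, constructible along the $\mathrm{Gr}_\nu$, for a subgroup of $\check G\times\mathbb G_m$ containing $\mathbb G_m$. In equivariant cohomology, naturally in $\mathcal E$,*
$$\mathrm H^\bullet(j_{\mu!}k\otimes\mathcal E)\cong\mathrm H^\bullet(i_\mu^!\mathcal E),\qquad\mathrm H^\bullet(j_{\mu*}k\otimes\mathcal E)\cong\mathrm H^\bullet(\mathcal E|_{\Pi_\mu}).$$
*The same holds for $(\mathcal X,Y)$, with $\mathbb G_m/\varpi$ in place of $\mathbb G_m$.*

*Proof.* Let $c$ be the codimension of $\mathcal M^\mu$. It is also the codimension of $\Pi_\mu$ in $\mathrm{Gr}_\mu$.

Orbit stratifications are Whitney, so by transversality the microsupports of $j_{\mu!}k$ and $\mathcal E$ meet only in the zero section. By [KS, Proposition 5.4.14],
$$R\mathcal Hom(j_{\mu!}k,k)\otimes\mathcal E\cong R\mathcal Hom(j_{\mu!}k,\mathcal E).$$
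That is, $j_{\mu*}k\otimes\mathcal E\cong j_{\mu*}j_\mu^!\mathcal E[2c]$. In particular $j_\mu^*\mathcal E\cong j_\mu^!\mathcal E[2c]$. Contracting $\mathcal M^\mu$ onto $\Pi_\mu$ now gives the second isomorphism.

For the first, the left side is $\mathrm H_c^\bullet(\mathcal M^\mu,j_\mu^!\mathcal E[2c])$. By the contraction principle, this is the cohomology of the $!$-restriction of $\mathcal E[2c]$ to $\Pi_\mu$. That restriction is $(i_\mu^!\mathcal E)|_{\Pi_\mu}$, which has the same cohomology as $i_\mu^!\mathcal E$. ∎

**Proposition 5.2.** *The parity sheaf $\mathcal F^\lambda$ exists. It is unique, self-dual up to shift, and equivariant for $\check H=\check G\times\mathbb G_m/\varpi$.*

*Proof.* Uniqueness and self-duality follow from [JMW, Theorem 2.12]. By equivariant formality, an indecomposable equivariant even complex stays indecomposable when the equivariance is forgotten. By induction on $|\Lambda|$, it therefore suffices to extend an $\check H$-equivariant even complex $\mathcal F$ across a closed stratum $\mathcal X^\mu$.

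Let $u$ be the inclusion of the complement of $\mathcal X^\mu$, and put $C=j_\mu^*u_*\mathcal F$. By [JMW, §4.1], there is an equivariant even complex $\mathcal E$ on $\overline{Y_\mu}$ that restricts to $k$ on $Y_\mu$. Tensor the triangle $u_!\mathcal F\to u_*\mathcal F\to j_{\mu*}C$ with $\mathcal E$ and take equivariant cohomology.

The first two complexes are iterated extensions of even shifts of the $j_{\nu!}k$ and of the $j_{\nu*}k$, respectively. By Lemma 5.1, they contribute even free modules over $\mathrm H_{\check H}^\bullet(\mathrm{pt})$. The third contributes $\mathrm H^\bullet_{\check H}(C)$.

By the Gysin sequence, $\mathrm H^\bullet_{\check H}(C)$ is killed by the Euler class of the normal bundle of $\mathcal X^\mu$. This class is a product of real affine roots. So it is nonzero in the polynomial ring $B=\mathrm H^\bullet_{\check H}(\Pi_\mu)$, which is finite over $\mathrm H^\bullet_{\check H}(\mathrm{pt})$. Thus $\mathrm H^\bullet_{\check H}(C)$ is torsion.

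The long exact sequence now shows that $\mathrm H^\bullet_{\check H}(C)$ is even and has projective dimension at most $1$ over $\mathrm H^\bullet_{\check H}(\mathrm{pt})$. By the Auslander–Buchsbaum formula, the same holds over $B$.

Choose generators over $B$. They give a triangle $C_1\to C_0\to C$ in which $C_0$ is a sum of even shifts of $k$. The cohomology of $C_1$ is even and free over $B$, so $C_1$ is also such a sum. Let $\widetilde{\mathcal F}$ be the cocone of $u_*\mathcal F\to j_{\mu*}C\to j_{\mu*}C_1[1]$. Then $j_\mu^*\widetilde{\mathcal F}=C_0$ and $j_\mu^!\widetilde{\mathcal F}=C_1$, so $\widetilde{\mathcal F}$ is an even extension of $\mathcal F$. ∎

## 6. Proof of Theorem 3

Let $\mathcal E=\bigoplus_\mu\mathcal E_\mu$ be $\mathcal S\mathsf T_\Lambda$, shifted on each component so as to be even. By Proposition 4.1, $E=\overline{\operatorname{End}}(\mathcal E)$. Define $E$-modules
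$$\mathsf M_\mu=\overline{\operatorname{Hom}}(i_{\mu!}k,\mathcal E),\qquad\mathsf N_\mu=\overline{\operatorname{Hom}}(\mathcal E,i_{\mu*}k)^*\cong\overline{\mathrm H}(\mathcal E|_{\Pi_\mu}).$$
The last isomorphism is Poincaré duality on $\Pi_\mu$. Both modules are killed by $e_\nu$ unless $\nu\ge\mu$.

By (4.2), $\mathsf M_\mu$ is free of rank $\dim(\mathsf T_\Lambda)_\mu$ over the local ring $C_\mu=\mathrm H^\bullet(\Pi_\mu,k)$. Also $e_\mu\mathsf M_\mu=C_\mu$. Put $\overline{\mathsf M}_\mu=\mathsf M_\mu\otimes_{C_\mu}k$. Then $\mathsf M_\mu$ is filtered by $\dim C_\mu$ copies of $\overline{\mathsf M}_\mu$.

**Lemma 6.1.** *We have $R\Delta_\mu\cong\overline{\mathsf M}_\mu$. The space $\operatorname{Ext}^i_E(\overline{\mathsf M}_\mu,\mathsf N_\nu)$ is $k$ if $i=0$ and $\mu=\nu$, and is zero otherwise.*

*Proof.* The complex $\mathcal E_\mu$ is an iterated extension of even shifts of the $i_{\nu!}k$ with $\nu\le\mu$, and $\nu=\mu$ occurs once. By parity, $Ee_\mu\to\mathsf M_\mu$ is surjective, with kernel filtered by modules $\mathsf M_\nu$ with $\nu<\mu$. So $\mathsf M_\mu$ has a projective resolution that starts with $Ee_\mu$ and continues with sums of $Ee_\nu$, $\nu<\mu$. Dually, $\mathsf N_\mu$ has an injective resolution that starts with $(e_\mu E)^*$ and continues with sums of $(e_\nu E)^*$, $\nu<\mu$.

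By Proposition 3.4 and Lemma 3.2(b), $R\Delta_\mu$ is a quotient of $Ee_\mu$ killed by all $e_\nu$ with $\nu<\mu$. So it is a quotient of $\mathsf M_\mu$. Since $\dim e_\mu R\Delta_\mu=1$, it is a quotient of $\overline{\mathsf M}_\mu$. Both have dimension $\dim(\mathsf T_\Lambda)_\mu$, so they are isomorphic.

If $\mu\not<\nu$, the injective resolution gives $\operatorname{Ext}^\bullet_E(\overline{\mathsf M}_\mu,\mathsf N_\nu)=(e_\nu\overline{\mathsf M}_\mu)^*$ in degree $0$, as claimed. Suppose $\mu<\nu$. A free resolution of $k$ over $C_\mu$ gives a resolution of $\overline{\mathsf M}_\mu$ by copies of $\mathsf M_\mu$. The projective resolution above gives $\operatorname{Ext}_E^\bullet(\mathsf M_\mu,\mathsf N_\nu)=0$, and the claim follows. ∎

For a $\mathbb G_m$-equivariant complex $\mathcal G$ on $\mathcal M$, define the $E$-module $\mathbb H(\mathcal G)=\overline{\mathrm H}(\mathcal G\otimes\mathcal E)$. We view complexes on $\mathcal X$ as complexes on $\mathcal M$.

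**Proposition 6.2.** *The module $\mathbb H(\mathcal F^\lambda)$ is indecomposable. It has a filtration by modules $\mathsf M_\mu$. It also has a filtration by modules $\mathsf N_\mu$, in which $\mathsf N_\mu$ occurs $d_{\lambda\mu}$ times.*

*Proof.* Let $j_\mu$ now be the inclusion of $\mathcal X^\mu$. On $\mathcal M^\mu\setminus\mathcal X^\mu$, the group $\mathbb G_m$ has finite stabilizers of order prime to $p$. So a power of $\hbar$ kills the cone of $k_{\mathcal M^\mu}\to k_{\mathcal X^\mu}$. It also kills the $!$- and $*$-extensions of this cone, so $\mathbb H$ vanishes on them. Lemma 5.1 therefore gives
$$\mathbb H(j_{\mu!}k)\cong\mathsf M_\mu,\qquad\mathbb H(j_{\mu*}k)\cong\mathsf N_\mu .$$

Both modules are even. So the two filtrations of $\mathcal F^\lambda$ by strata give the two filtrations of $\mathbb H(\mathcal F^\lambda)$. The multiplicity of $\mathsf N_\mu$ is the total rank of $j_\mu^!\mathcal F^\lambda$, which is $d_{\lambda\mu}$ by self-duality.

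Let $\mathcal G$ be an iterated extension of even shifts of the $j_{\mu!}k$, and $\mathcal G'$ one of even shifts of the $j_{\nu*}k$. We claim that
$$\overline{\operatorname{Hom}}(\mathcal G,\mathcal G')\longrightarrow\operatorname{Hom}_E(\mathbb H\mathcal G,\mathbb H\mathcal G')$$
is bijective. Both sides turn such extensions into short exact sequences, the left by parity and the right by Lemma 6.1. So we may take $\mathcal G=j_{\mu!}k$ and $\mathcal G'=j_{\nu*}k$.

If $\mu\ne\nu$, both sides vanish. If $\mu=\nu$, the left side is $C_\mu$, and the right side has the same dimension by Lemma 6.1. The support of $\mathcal E_\mu$ meets $\overline{\mathcal X^\mu}$ exactly in $\Pi_\mu$. Hence $e_\mu\mathbb H\mathcal G=C_\mu=e_\mu\mathbb H\mathcal G'$, and an element of $C_\mu$ acts by multiplication. So the map is injective, and the claim follows.

In particular $\operatorname{End}_E(\mathbb H\mathcal F^\lambda)=\overline{\operatorname{End}}(\mathcal F^\lambda)$. Now $\mathcal F^\lambda$ is an even complex equivariant for $\mathbb G_m/\varpi$. The generator of $\mathrm H^2_{\mathbb G_m/\varpi}(\mathrm{pt})$ pulls back to $p\hbar=0$. By equivariant formality, $\overline{\operatorname{End}}(\mathcal F^\lambda)$ is therefore the ordinary algebra $\operatorname{End}^\bullet(\mathcal F^\lambda)$. This is a finite-dimensional graded algebra with local degree zero part, so it is local. ∎

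*Proof of Theorem 3.* By Lemma 6.1 and Proposition 6.2, $\mathbb H(\mathcal F^\lambda)$ is filtered by the $R\Delta_\mu$. By Proposition 3.4, it equals $RP_\lambda$ for an indecomposable object $P_\lambda\in\mathcal A^\Delta$. For $\mu\in\Lambda$,
$$\operatorname{Hom}^i(P_\lambda,\Delta_\mu)=\operatorname{Ext}_E^i(\overline{\mathsf M}_\mu,\mathbb H\mathcal F^\lambda).$$
This vanishes for $i>0$ and has dimension $d_{\lambda\mu}$ for $i=0$.

By induction on $\mu$, using the surjection $\Delta_\mu\to\mathrm{IC}_\mu$, we get $\operatorname{Hom}^{>0}(P_\lambda,\mathrm{IC}_\mu)=0$ for all $\mu\in\Lambda$. So $P_\lambda$ is an indecomposable projective in the Serre subcategory generated by these simple objects. The least $\mu$ with $\operatorname{Hom}(P_\lambda,\Delta_\mu)\neq0$ is $\lambda$, so $P_\lambda$ is the projective cover of $\mathrm{IC}_\lambda$. Hence $[\Delta_\mu:\mathrm{IC}_\lambda]=d_{\lambda\mu}$. ∎

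## 7. Proof of Theorem 1

Write $\operatorname{av}$ for averaging over $W$. By Lemma 3.1(a,c) and Proposition 3.3, $K(\mathcal C)_{\mathbb Q}$ is free over $\mathbb Q[X]^W$ on $[\mathcal U]$, and $[A_\mu]=\operatorname{av}(e^\mu)[\mathcal U]$. Theorem 3 therefore says
$$[\mathrm{IC}_\lambda]=f_\lambda\,[\mathcal U],\qquad f_\lambda=\sum_\mu c_{\mu\lambda}\operatorname{av}(e^\mu).\tag{7.1}$$
Expanding the exponentials, the degree $j$ term of $f_\lambda$ is $f_{\lambda,j}/|W|$.

In the same way $K^G(\mathcal N)_{\mathbb Q}=\mathbb Q[X]^W$, with $[\bar A_\mu]=\operatorname{av}(e^\mu)$ [Be, Ac]. For a closed $G$-stable subset $\mathcal N'\subset\mathcal N$, the map $K^G(\mathcal N')\to K^G(\mathcal N)$ is injective, because both groups have bases of simple perverse coherent sheaves.

Equivariant Riemann–Roch [EG] identifies the completions of these rational $K$-groups at the augmentation ideal with the completed equivariant Chow groups. It is compatible with proper direct image and with the Chern character, and it sends a sheaf to its support cycle plus terms of lower dimension. So the Chow group of $\mathcal N$ is free over $\operatorname{Sym}(X_{\mathbb Q})^W$ on $[\mathcal N]$. Write $[\overline O]=J'_O[\mathcal N]$.

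Since completion is exact, the Chow group of each $\mathcal N'$ injects into that of $\mathcal N$. Hence the $J'_O$ are linearly independent. Moreover, a complex supported on $\overline O$ with generic multiplicity $m$ has class
$$m\,J'_O+(\text{terms of degree}>\operatorname{codim}O).\tag{7.2}$$

To compute $J'_O$, let $\mathcal R\subset T^*\mathcal B$ be the subbundle obtained by pulling back to $\mathcal B$ the Jacobson–Morozov resolution of $\overline O$ [J2, §8]. The complex $R\pi_*\mathcal O_{\mathcal R}$ is supported on $\overline O$ and restricts to $\mathcal O_O$. By the Koszul resolution and Weyl's denominator formula for $W_0$, its class is
$$\operatorname{av}\prod_{\alpha\in\Phi_0^+\cup\Phi_1}(1-e^\alpha)=\frac1{|W_0|}\operatorname{av}\prod_{\alpha\in\Phi_0\cup\Phi_1}(1-e^\alpha).$$
The number $|\Phi_0\cup\Phi_1|=\operatorname{codim}O$ is even, so (7.2) gives $J'_O=J_O/|W|$.

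Good filtrations give a map $\operatorname{gr}:K(\mathcal C)\to K^G(\mathcal N)$, which sends $[\mathrm{IC}_\lambda]$ to $f_\lambda$. Put $O=G\chi_\lambda$. The complex $\mathrm{IC}_\lambda$ is supported on the cone $\overline O^{(1)}$, with generic multiplicity $(-1)^ap^N\dim L_\lambda$.

A good filtration over $\mathcal U$ is also good over the $p$-centre, whose associated graded consists of the $p$-th powers. The Frobenius map of $\overline O$ has degree $p^{\dim O}$. So the associated graded class is supported on $\overline O$ with multiplicity $(-1)^ap^{N-\dim O}\dim L_\lambda$. Now (7.2) gives (a).

For (b), let $L$ be a simple $U_\chi$-module and $O=G\chi$. The restricted module $\operatorname{Hom}_k(\mathrm{St}_\chi,L)$ contains a simple module $V$, which is a $G$-module with restricted highest weight $\xi$. So $L$ is a quotient of $\mathrm{St}_\chi\otimes V$. Consider
$$M=R\Gamma(\mathcal D|_{\mathcal R^{(1)}})\otimes V .$$
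It is supported on $\overline O^{(1)}$ and restricts to $\mathcal U|_{O^{(1)}}\otimes V$. By Lemma 2.1, its class involves some $\mathrm{IC}_\lambda$ such that $L$ occurs in $L_\lambda$.

By the Koszul resolution, $[M]$ is a combination of classes $[A_{\nu+p\gamma}]$, where $\nu$ is a weight of $V$ and $\gamma$ is a sum of distinct positive roots. By Theorem 3, $\lambda\le(\nu+p\gamma)^+\le\xi+p\sum_{\alpha>0}\alpha$ for some such $\nu,\gamma$. ∎

## 8. Proof of Theorem 2

**(a)** Put $\Sigma=-\chi+\mathfrak t^*\subset\mathfrak g^*$. It is fixed pointwise by $Z$. The scheme $\Sigma\cap\mathcal N$ is the spectrum of the coinvariant algebra of $W$, so it has length $|W|$ and is supported at $-\chi$. By Lemma 2.1, derived restriction from $\mathfrak g^{*(1)}$ to $\Sigma^{(1)}$ defines a map
$$\Psi:K(\mathcal C)\to K(\mathscr C_\chi).$$

The simple modules $\mathrm{St}_\chi$ and $Z_\chi((p-1)\rho)$ have the same central character and the same graded dimension. So they are isomorphic in $\mathscr C_\chi$, and
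$$\Psi[\mathcal U\otimes V]=|W|\sum_\nu\dim V_\nu\,[Z_\chi(\nu+(p-1)\rho)].$$
By (7.1),
$$\Psi[\mathrm{IC}_\lambda]=\sum_\mu c_{\mu\lambda}\sum_{w\in W}[Z_\chi(w\mu+(p-1)\rho)].\tag{8.1}$$
The summand depends only on $W_Iw$ [J1, §11.9].

Suppose $\chi_\lambda=\chi$. Near $-\chi$, the complex $\mathrm{IC}_\lambda$ is a vector bundle on $O^{(1)}$ in degree $a$. We restrict it in two steps, first to $\mathfrak l^*=(\mathfrak g^*)^Z$ and then to $\Sigma$.

The scheme $O\cap\mathfrak l^*=O^Z$ is smooth, and near $-\chi$ it is the regular nilpotent orbit of $\mathfrak l^*$. The excess conormal space of this clean intersection is $\mathfrak g_\chi/\mathfrak l_\chi$. After Frobenius twist, its exterior powers contribute $\prod_\beta(1-e^{p\beta})$. Inside $\mathfrak l^*$, the regular orbit meets $\Sigma$ properly, with length $|W_I|$. Thus
$$\Psi[\mathrm{IC}_\lambda]=(-1)^a|W_I|\prod_\beta(1-e^{p\beta})\,[L_\lambda].$$
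Comparing with (8.1) proves (a).

**(b)** Since $\chi$ is regular in $\mathfrak l$, the group $Z^\circ$ is a maximal torus of $F$, with centralizer $Z$ [J2, §5]. Put $H=G_\chi^\circ Z$, a normal subgroup of $G_\chi$, and put $L=L_\chi(\xi)$.

The group $H$ fixes the class of the $U_\chi$-module $L$. So a central extension $\widetilde H$ of $H$ by $\mathbb G_m$ acts on $L$. The extension splits over $Z$ by the grading. It splits over the Frobenius kernel $H_1$ by the action of $\mathfrak g_\chi$, and this copy of $H_1$ is normal.

By Clifford theory, the simple $(U_\chi,H)$-modules containing $L$ are the modules $L\otimes V$, where $V$ is a simple $\widetilde H/H_1$-module of $\mathbb G_m$-weight $-1$. These are the modules $V_\nu$ of highest $Z$-weight $p\nu$, where $\nu\in\Gamma$ satisfies
$$\langle\nu,\beta^\vee\rangle+b_\beta\ge0\quad\text{for all simple roots }\beta\text{ of }F^\circ.\tag{8.2}$$
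Here the integers $b_\beta$ depend only on $L$, and the left sides of (8.2) are the Dynkin labels of $V_\nu$.

An element of $N_F(Z^\circ)\setminus Z$ acts on $\bar\nu$ through some $w\in W\setminus W_I$. So it lowers the height of $\nu$ by an amount that tends to $\infty$ with $\nu$. The weights of $L\otimes V_\nu$ lie within bounded distance of the convex hull of the orbit of $p\nu$ under the Weyl group of $F^\circ$. Therefore the conjugates of $L\otimes V_\nu$ by nontrivial elements of $G_\chi/H$ lie in heights arbitrarily far below that of $p\nu$.

For large $\nu$, it follows that $\operatorname{Ind}_H^{G_\chi}(L\otimes V_\nu)$ is simple. Call it $L_{\lambda(\nu)}$. Conversely, suppose a simple $(U_\chi,G_\chi)$-module has $L_\chi(\xi+p\nu)$ as a constituent of maximal height. Its restriction to $H$ then has the summand $L\otimes V_\nu$, so it is $L_{\lambda(\nu)}$.

The constituents of maximal height can be read off from (a). Indeed, each $1-e^{p\beta}$ is invertible in the completion, and $[Z_\chi(\xi')]-[L_\chi(\xi')]$ involves only smaller heights.

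We have shown that
$$e^{-p\nu}[L_{\lambda(\nu)}]-v_\nu[L]\longrightarrow0\quad\text{as }\nu\to\infty,\qquad v_\nu=e^{-p\nu}\operatorname{ch}V_\nu .$$
Coefficientwise, $0\le v_\nu\le v_\infty:=\prod_{\beta\in\Phi_F^+}(1-e^{-p\beta})^{-1}$. We now find a sequence along which $v_\nu\to v_\infty$.

The prime $p$ does not divide the order of the fundamental group of the derived group of $F^\circ$. For factors of $G$ of type $A$, that derived group is simply connected. For the other factors, the root system of $F^\circ$ has index of connection divisible only by bad primes [LS, Chapters 3 and 22].

So for every $r$ there are arbitrarily large $\nu$ for which all labels (8.2) are congruent to $-1$ modulo $p^r$. By Steinberg's tensor product theorem, $V_\nu$ then has the $r$-th Steinberg module as a tensor factor. Hence $v_\nu\to v_\infty$ as $r\to\infty$. This proves the formula for $\operatorname{ch}L$.

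Finally, by positivity, $v_\nu\operatorname{ch}L\to v_\infty\operatorname{ch}L$ forces $v_\nu\to v_\infty$. This gives the statement about classes. Inverting the resulting unitriangular matrix gives the decomposition numbers.

**(c)** For $GL_n$, the group $G_\chi$ is connected and $F$ is a product of general linear groups. So we can choose $\nu$ making all labels (8.2) zero. Then $\dim V_\nu=1$, and $L\otimes V_\nu$ is a simple $(U_\chi,G_\chi)$-module restricting to $L$. ∎

## 9. Two examples

**Subregular $\mathfrak{sl}_3$.** Let $\mu$ lie in the open fundamental $p$-alcove, let $\theta$ be the highest root, and put $r=p-\langle\mu,\theta^\vee\rangle$. For $\lambda=\mu+r\theta$ we have $f_\lambda=\operatorname{av}(e^\lambda-e^\mu)$. Since $|\lambda|^2-|\mu|^2=2pr$, we get $f_{\lambda,2}=-pr\,J_O$ for the subregular orbit $O$. So $\dim L_\lambda=p^2r$, in agreement with Jantzen's computation.

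**$GL_2$ with $p=2$.** Label $\lambda$ by $\langle\lambda,\alpha^\vee\rangle$, and consider the linked labels $1,3,5,7$. Transversally to $\mathcal X^7$, the variety $\overline{\mathcal X^3}$ is the quadric cone $xz=y^2$. In characteristic $2$ this gives $d_{3,7}=2$, while the other entries on and above the diagonal are $1$. Hence
$$[\mathrm{IC}_7]=[A_7]-[A_5]-[A_3]+[A_1].$$
Theorem 1 gives $\chi_7=0$ and $\dim L_7=2$. This is the correct dimension of the simple module with highest weight $4$. The ordinary Kazhdan–Lusztig value $d_{3,7}=1$ would give $3$.
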